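# Contours of the Brownian Sheet and of Related Space-Time Gaussian Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** A level set of a rough random surface falls into infinitely many pieces, and its dimension need not be that of a single contour. In this paper we compute the dimension of contours for every planar Gaussian field whose variogram has leading term $\sigma_1|x|+\sigma_2|t|$, with a power-law remainder. Almost surely, every contour at every level has Hausdorff dimension $(1+\sqrt{17})/4$. For additive Brownian motion this proves a conjecture of Pete (2008). The result also covers the Brownian sheet, the stochastic wave equation on the line and exponential space-time models of Gneiting (2002). The same proof extends the theorem of Dalang and Mountford (2021) on boundaries of Brownian bubbles to all these fields and to all levels simultaneously.

**Running head:** Contours of Space-Time Gaussian Models.

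**AMS Classification numbers:** 60G60, 60G15, 60G17, 28A80.

**Key words:** Brownian sheet, additive Brownian motion, space-time models, contours, Hausdorff dimension, critical exponents.

## 1 Introduction

The Hausdorff dimension of level sets is a standard measure of the roughness of a random surface. For anisotropic space-time Gaussian models, Xue and Xiao (2011) expressed it through the exponents of the variogram, and they suggested using fractal dimensions to estimate these exponents. What one follows on a map, however, is a single *contour*, that is, a connected component of a level set with more than one point. A formula for the whole level set gives only an upper bound for the dimension of a contour.

This question has been studied most closely for the Brownian sheet and for its local approximation, additive Brownian motion. The level sets of the sheet have dimension $3/2$ [Adler (1978)], but a typical point lies on no contour [Kendall (1980)]. Dalang and Walsh (1993) studied *bubbles*, the components of the set where the field exceeds a given level, and Mountford (1993) bounded the dimension of their boundaries. Dalang and Mountford (2021) determined this dimension for both fields at a fixed level. It equals
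$$D_1=\tfrac14\Big(1+\sqrt{13+4\sqrt5}\Big)\approx1.421 .$$

Less is known about contours. Dalang and Mountford (1996) showed that a Jordan curve in a level set of the sheet is nowhere differentiable, and in (2001) they constructed such a curve for additive Brownian motion. Pete (2008) found that the expected length of cycles in a lattice analogue, corner percolation, has the exponent
$$D_2=\tfrac14\big(1+\sqrt{17}\big)\approx1.281 .$$
He conjectured that $D_2$ is the Hausdorff dimension of the level curves of additive Brownian motion. Dalang and Mountford (2021) record this problem as open.

In this paper we prove the conjecture and show that the answer is universal. Under a condition on the variogram alone, every contour has dimension $D_2$ and every bubble boundary has dimension $D_1$. No Markov property, stationarity or local nondeterminism is assumed. The conclusions hold for all levels at once, and they persist when any function that is Hölder continuous of order greater than $1/2$ is added to the field.

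The proof has two parts. First, we explore the four halves of two Brownian paths in a way that produces an exact renewal process driving a Bernoulli–Laplace urn. Both exponents then follow from the gambler's ruin formula. Second, we prove counting estimates for additive Brownian motion that survive small perturbations and fail with probability smaller than any power of the resolution. They therefore hold in all small squares simultaneously, so no independence between scales is needed for the field itself.

Section 2 introduces the models. Section 3 describes the exploration and the escape exponents. Section 4 contains the main theorem, Section 5 applies it to specific models, and Section 6 gives the proofs.

Some conventions are used throughout. Distances in $\mathbb R^2$ are taken in the maximum norm. Squares and rectangles are closed, with sides parallel to the axes. A *continuum* is a compact connected set with more than one point. Events indexed by $\varepsilon$ hold *with overwhelming probability* (w.o.p.) if they fail with probability $O(\varepsilon^k)$ for every $k$ as $\varepsilon\to0$. The letters $c$ and $C$ stand for positive constants that may change from line to line.

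## 2 Locally additive Gaussian models

*Additive Brownian motion* is the field
$$A(s,t)=f(s)-g(t),$$
where $f$ and $g$ are independent two-sided standard Brownian motions. Its variogram is $|s|+|t|$.

Let $O\subset\mathbb R^2$ be open and connected, and let $X=\{X(z),z\in O\}$ be a real-valued centered Gaussian field with continuous sample paths. We assume the following.

**(A)** There are $\delta\in(0,1]$ and positive, locally $\delta$-Hölder functions $\sigma_1,\sigma_2$ on $O$ such that, locally uniformly in $z$,
$$\mathbb E\big(X(z+y)-X(z)\big)^2=\sigma_1(z)|y_1|+\sigma_2(z)|y_2|+O(|y|^{1+\delta})\qquad\text{as }y\to0 .$$

Condition (A) is used only through the next statement.

**Proposition 2.1.** *Let $T\subset O$ be compact. For $z\in T$ and small $r>0$, the field $X$ can be coupled with an additive Brownian motion $A$ so that, w.o.p. as $r\to0$ and uniformly in $z$,*
$$\sup_{y\in[0,1]^2}\Big|\frac{X(z+ry)-X(z)}{\sqrt r}-A\big(\sigma_1(z)y_1,\sigma_2(z)y_2\big)\Big|\le r^{\delta/9}. \tag{2.1}$$

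**Remark 2.2.** Condition (A) sharpens Condition (D1) of Xue and Xiao (2011) in the case where both exponents are $1/2$. It prescribes the leading term of the variogram, whereas (D1) prescribes only its order. We make no claim about other exponents or about isotropic fields such as Lévy's Brownian motion.

## 3 Escape probabilities of additive Brownian motion

Regard $f(s),f(-s),g(t),g(-t)$, for $s,t\ge0$, as four independent Brownian motions, each with its own clock. Suppose that they have been stopped so that all four paths so far lie in a *window* $[b,a]$. Suppose also that two motions, called *upper*, are at $a$, and that the other two, called *lower*, are at $b$.

A *round* enlarges the window by alternating the following steps, beginning with an upper step. The names upper and lower are kept during the round, and hitting times are counted from its start.

* **Upper step.** For each upper motion, take its maximum before it hits the current bottom of the window. The smaller of the two maxima becomes the new top. The motion with the smaller maximum is stopped when it hits the bottom. The other is stopped when it first hits the new top.
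* **Lower step.** This is the mirror image, applied to the lower motions and the current top.

The round ends with the first step that leaves the window unchanged. Let $[b^*,a^*]$ be the final window, and put $w=a-b$ and $w^*=a^*-b^*$. All four paths lie in $[b^*,a^*]$. Both upper motions have visited $a^*$, and both lower motions have visited $b^*$. One upper and one lower motion have *changed sides*, and the other two are stopped at their first visits to $a^*$ and $b^*$. So we can rename the motions and begin another round.

The alternation is borrowed from the algorithm of Dalang and Walsh (1993). Here the motions are paired by their side of the window, whichever coordinate they belong to, and this creates the symmetry in the next lemma. For a single two-sided path, a renewal structure on the logarithmic scale of heights is known from Le Doussal, Monthus and Fisher (1999) and Cheliotis (2005).

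**Lemma 3.1.** *A round ends almost surely. After Brownian scaling to the initial window $[0,1]$, successive rounds are independent and identically distributed. The pair that changes sides is uniform among the four possibilities. It is independent of every function of the round that is symmetric in the two upper motions and in the two lower motions. Moreover,*
$$\psi(\lambda):=\mathbb E\,(w^*/w)^\lambda=\frac4{(1-\lambda)(4-\lambda)},\qquad 0\le\lambda<1. \tag{3.1}$$

After $k$ rounds, let $[b_k,a_k]$ be the window, $w_k$ its width and $R_k$ the explored rectangle in the $(s,t)$-plane. Let $S_k\in\{0,1,2\}$ be the number of halves of $f$ that are upper. By Lemma 3.1, $S_k$ is the Bernoulli–Laplace chain, with transition matrix
$$P=\begin{pmatrix}0&1&0\\ \tfrac14&\tfrac12&\tfrac14\\ 0&1&0\end{pmatrix}.$$
If $S_k=0$, then $A\le0$ on $\partial R_k$. If $S_k=2$, then $A\ge0$ there.

We treat bubbles ($j=1$) and contours ($j=2$) in parallel. For $j=1$ the state $0$ is *forbidden*, and for $j=2$ the states $0$ and $2$ are forbidden. The restriction of $P$ to the remaining, *allowed*, states has spectral radius
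$$\rho_1=\frac{1+\sqrt5}4,\qquad \rho_2=\frac12 .$$
The equation $\rho_j\psi(\lambda_j)=1$ gives
$$\lambda_1=\frac{5-\sqrt{13+4\sqrt5}}2,\qquad\lambda_2=\frac{5-\sqrt{17}}2,\qquad D_j=\frac{3-\lambda_j}2. \tag{3.2}$$

Let $E_1(\varepsilon,r)$ be the event that a path in $\{A>-\varepsilon\}$ joins the origin to the boundary of $[-r,r]^2$. Let $E_2(\varepsilon,r)$ be the event that, in addition, some path in $\{A<\varepsilon\}$ does so. Put $\kappa=1/100$.

**Theorem 3.2.** *Let $j\in\{1,2\}$.*

(i) *If $0<\lambda<\lambda_j$, then $\mathbb P(E_j(\varepsilon,r))\le C(\varepsilon/\sqrt r)^\lambda$ for all $\varepsilon,r>0$.*

(ii) *If $\lambda>\lambda_j$, there are $c,L>0$ such that, for small $\varepsilon$, the following event $G_j(\varepsilon)$ has probability at least $c\varepsilon^\lambda$.*

* *On $[-1,1]$ we have $|f(s)-s|<\kappa$ and $|g(t)-t|<\kappa$.*
* *Some rectangle in $[-\varepsilon^2,\varepsilon^2]^2$ on which $|A|<L\varepsilon$ contains the origin and points $p,q$ with $A(p)>10\varepsilon$ and $A(q)<-10\varepsilon$.*
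* *A path in $[-1,1]^2\cap\{A>10\varepsilon\}$ joins $p$ to $(1,-1)$. If $j=2$, a path in $[-1,1]^2\cap\{A<-10\varepsilon\}$ also joins $q$ to $(-1,1)$.*

In particular, $\mathbb P(E_j(\varepsilon,1))=\varepsilon^{\lambda_j+o(1)}$. The exponent $\lambda_1$ was first obtained by Dalang and Mountford (2021), and the lattice counterpart of $\lambda_2$ by Pete (2008). Their results are not used below.

## 4 Fractal properties of contours and bubbles

Call $\varphi:O\to\mathbb R$ a *trend* if on every compact set it is Hölder continuous of some order greater than $1/2$. Constant trends give ordinary level sets. Our main result is the following.

**Theorem 4.1.** *Let $X$ satisfy Condition (A). With probability 1, the following statements hold for all trends $\varphi$ simultaneously.*

(i) *Every continuum contained in $\{X=\varphi\}$ has Hausdorff and box dimension*
$$D_2=\frac{1+\sqrt{17}}4 .$$
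*Every component of $\{X=\varphi\}$ with more than one point has Hausdorff and packing dimension $D_2$. So does the union of these components, if it is nonempty.*

(ii) *If $X<\varphi$ somewhere, then the boundary in $O$ of every component of $\{X>\varphi\}$ has Hausdorff and packing dimension*
$$D_1=\frac{1+\sqrt{13+4\sqrt5}}4 .$$

Continua as in (i) exist whenever $X-\varphi$ takes both signs, because a closed totally disconnected set cannot separate a planar domain.

The theorem is deduced from the next proposition, in which the perturbation $Y$ may depend on $A$ in any way.

**Proposition 4.2.** *Fix $c_0,\zeta\in(0,1)$ and put $\Delta=1/\log(1/\varepsilon)$. W.o.p. the following statements hold for every rectangle $R\subset[0,1]^2$ with sides at least $c_0$, every continuous $Y:R\to\mathbb R$ with $|Y-A|\le\varepsilon$, and every $u\in\mathbb R$.*

(a) *Let $\Gamma_1$ be the set of points of $\{Y=u\}$ that lie on a connected subset of $\{Y\ge u\}$ of diameter at least $c_0$. Define $\Gamma_2$ likewise, with connected subsets of $\{Y=u\}$. Then $\Gamma_j$ can be covered by $\varepsilon^{-2D_j-\zeta}$ balls of radius $\varepsilon^2$.*

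(b) *Every continuum in $\{Y=u\}$ of diameter at least $c_0$ contains at least $\varepsilon^{-2D_2+\zeta}$ points that are $\varepsilon^2$-separated.*

(c) *Suppose that $Y(p)\ge u+4\Delta$ and $\min_RY\le u-4\Delta$. Let $U$ be the component of $\{Y>u\}$ containing $p$. Then there are at least $\varepsilon^{-2D_1+\zeta}$ $\varepsilon^2$-separated points of $R$, each within distance $\varepsilon^2$ both of a point of $U$ where $Y\ge u+\varepsilon$ and of a point where $Y\le u-\varepsilon$.*

(d) *Suppose that $Y(p)\ge u+5\Delta$ and $\min_RY>u-4\Delta$. Then the component of $\{Y>u\}$ containing $p$ has, on each side of $R$, a point where $Y\ge u+5\Delta$.*

## 5 Applications to some space-time models

### 5.1 The Brownian sheet and the wave equation

Additive Brownian motion satisfies (A) with $\sigma_1=\sigma_2=1$. For the Brownian sheet on $(0,\infty)^2$, the variance of an increment is the area of the symmetric difference of two rectangles. This area is $z_2|y_1|+z_1|y_2|+O(|y|^2)$, so (A) holds again.

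**Corollary 5.1.** *Almost surely, every contour of additive Brownian motion, and every contour of the Brownian sheet on $(0,\infty)^2$, has Hausdorff dimension $(1+\sqrt{17})/4$. The same is true of every arc or Jordan curve contained in one of their level sets.*

Consider next the equation $\partial_t^2v=\partial_x^2v+F(v)+\dot W$ on the line, with space-time white noise, zero initial data and Lipschitz $F$. Use the coordinates $z=(t+x,t-x)$. When $F=0$, the same area computation gives (A) on $\{t>0\}$, with $\sigma_1=\sigma_2$ proportional to $t$. A nonzero $F$ adds a random locally Lipschitz function. Since Theorem 4.1 is uniform in the trend, its conclusions hold for $v$.

### 5.2 Stationary covariance models

Among the nonseparable covariances of Gneiting (2002) on $\mathbb R\times\mathbb R$ are
$$C(x,t)=\frac{\sigma^2}{(1+a|t|)^{\tau}}\exp\Big(-\frac{c|x|}{(1+a|t|)^{\beta/2}}\Big), \tag{5.1}$$
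where $\sigma,a,c,\tau>0$, $0\le\beta\le1$ and $\tau\ge\beta/2$. Their variogram is $2\sigma^2(c|x|+a\tau|t|)+O(x^2+t^2)$. The separable covariance $e^{-c|x|-a|t|}$ has an expansion of the same form.

**Corollary 5.2.** *For these models, whatever the parameters, almost surely all contours have dimension $D_2$, and all bounded bubbles have boundaries of dimension $D_1$.*

The level sets of such models have dimension $2-H=3/2$, with $H=1/2$ [cf. Xue and Xiao (2011, Sections 5 and 6)]. Applying that formula to a single contour would give the wrong value $H\approx0.72$. The value $D_2$ also differs from $(3-H)/2=5/4$, which Kondev, Henley and Salinas (2000) conjecture for isotropic self-affine surfaces.

## 6 Proofs

### Proof of Proposition 2.1

The two fields compared in (2.1) vanish at $y=0$. By (A), their variograms, and hence their covariances, differ by $O(r^\delta)$ on $[0,1]^2$.

Take a grid of mesh comparable to $r^{\delta/4}$. It has $O(r^{-\delta/2})$ points, so the covariance matrices $\Sigma,\Sigma'$ of the two fields on the grid satisfy $\|\Sigma-\Sigma'\|\le Cr^{\delta/2}$ in operator norm. For nonnegative definite matrices,
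$$\|\Sigma^{1/2}-\Sigma'^{1/2}\|\le\|\Sigma-\Sigma'\|^{1/2}$$
[Bhatia (1997, Theorem X.1.1)]. Realize the grid values as $\Sigma^{1/2}N$ and $\Sigma'^{1/2}N$, with one standard normal vector $N$. Complete each field according to its conditional law.

At each grid point the difference has standard deviation at most $Cr^{\delta/4}$. Both variograms are at most $C|y|$. By Dudley's bound and Gaussian concentration, w.o.p. both fields oscillate by at most $r^{\delta/8}\log(1/r)$ on every grid square. This proves (2.1). ∎

### Proof of Lemma 3.1

Ties have probability zero. Whether a given step is complete by deterministic times $t_1,\dots,t_4$ on the four clocks can be read from the paths up to those times. The usual dyadic approximation therefore gives the strong Markov property: after each step, the four continuations are independent Brownian motions, independent of the past.

Let $v_n$ be the width after $n$ steps, with $v_0=w$. At the start of step 1 or step 2, both active motions are at one end of the window, and their target is the other end. The gambler's ruin formula gives
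$$\mathbb P(v_{n+1}>x\mid\text{past})=v_n^2/x^2,\qquad x\ge v_n,\quad n=0,1 .$$
At the start of a later step $n+1$, one active motion is at distance $v_n$ from the target. The other is at its previous target, at distance $v_n-v_{n-1}$ from the new one. Hence
$$\mathbb P(v_{n+1}>x\mid\text{past})=\Big(1-\frac{v_{n-1}}{v_n}\Big)\frac{v_n^2}{x^2},\qquad x\ge v_n,\quad n\ge2 .$$

Thus each enlargement multiplies the width by a fresh factor $Z$ with density $2x^{-3}$ on $(1,\infty)$. From the second enlargement on, an enlargement by $Z$ is the last one with probability $1/Z$. We have $\mathbb EZ^\lambda=2/(2-\lambda)$ and $\mathbb EZ^{\lambda-1}=2/(3-\lambda)$. Summing over the number of enlargements gives
$$\frac2{2-\lambda}\sum_{i\ge0}\Big(\frac2{2-\lambda}-\frac2{3-\lambda}\Big)^i\frac2{3-\lambda}=\frac4{(2-\lambda)(3-\lambda)-2}.$$
This is (3.1), and the case $\lambda=0$ shows that the round ends almost surely.

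The strong Markov property and scaling show that the rounds are i.i.d. Exchanging the two upper motions, or the two lower motions, preserves the law of a round. These exchanges act transitively on the four possible pairs, which proves the remaining assertion. ∎

### Proof of Theorem 3.2

For $\eta\in(0,1/2)$, call a round with initial width $w$ *good* if it has the following properties.

* **(R1)** During the round, each upper motion rises by $\eta w$ before it falls by $w/2$, and each lower motion falls by $\eta w$ before it rises by $w/2$. Displacements are measured from the starting values.
* **(R2)** For each upper motion $B$ and lower motion $B'$, there is a path in the product of their time intervals along which $B-B'\ge\eta w$. It leads from the pair of starting times to the pair of first visits to $a^*$ and $b^*$.
* **(R3)** We have $w^*\le w/\eta$, and each motion runs for time at most $w^2/\eta$.

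Goodness is scale invariant, and it is symmetric in the sense of Lemma 3.1. By (R1), a good round has $w^*\ge(1+\eta)w$.

Almost every round is good for all small $\eta$. Only (R2) needs an argument. Keep $B$ at its first visit to the current top and $B'$ at its first visit to the current bottom. In an upper step, $B$ reaches the new top before it hits the current bottom, so its time can be advanced with $B-B'>0$. The same holds for $B'$ in a lower step. There are finitely many steps, so $B-B'$ has a positive minimum on the resulting path.

**(i)** By scaling we may take $\varepsilon=1$ and $r\ge3$. To start the exploration, put $a_0=1/\eta$ and consider the minimum of each motion before it hits $a_0$. Let $b_0$ be the second largest of the four minima. Stop the two motions with the largest minima at $a_0$, and stop the other two when they first hit $b_0$. The strong Markov property holds as before. Also $w_0\ge1/\eta$ and $\mathbb P(w_0>x)\le4(\eta x)^{-3}$.

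Suppose that $S_k=0$ and that round $k+1$ is good. Extend both halves of $f$ until they reach $b_k-\eta w_k$, and both halves of $g$ until they reach $a_k+\eta w_k$. On the resulting rectangle $f\le a_k$ and $g\ge b_k$. Hence $A\le-\eta w_k\le-1$ on its boundary. If $S_k=2$, the mirror construction gives $A\ge1$ on the boundary. In both cases $|f|,|g|\le2w_k$ on the rectangle.

Let $\nu$ be the first $k$ such that $S_k$ is forbidden and round $k+1$ is good. On $E_j(1,r)$, one of the four motions must then stay in $[-2w_\nu,2w_\nu]$ up to time $r$.

By Lemma 3.1, $\mathbb E[w_k^\lambda;\nu\ge k]\le C\|M^k\|$, where
$$M(i,i')=P(i,i')\times\begin{cases}\psi(\lambda)&\text{if $i$ is allowed},\\ \mathbb E[(w^*/w)^\lambda;\text{ not good}]&\text{if $i$ is forbidden}.\end{cases}$$
As $\eta\to0$, the spectral radius of $M$ tends to $\rho_j\psi(\lambda)<1$. Fix $\eta$ for which it is less than $1$. Then $\nu<\infty$ almost surely and $\mathbb Ew_\nu^\lambda<\infty$. Therefore
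$$\mathbb P(E_j(1,r))\le\mathbb P\Big(w_\nu>\frac{\sqrt r}{\log r}\Big)+4\,\mathbb P\Big(\sup_{[0,r]}|f|\le\frac{2\sqrt r}{\log r}\Big)\le C\Big(\frac{\log r}{\sqrt r}\Big)^\lambda .$$
Since $\lambda<\lambda_j$ is arbitrary, the logarithm can be dropped.

**(ii)** We may assume $\lambda<1$. Fix $\eta$ so small that $\rho_j\mathbb E[(w^*/w)^\lambda;\text{ good}]>1$. Choose $\lambda'\in(0,\lambda)$ at which this expression equals $1$. Put $w_0=11\varepsilon/\eta$ and $L=12/\eta$.

With a positive probability that does not depend on $\varepsilon$, all four motions leave $(-w_0/2,w_0/2)$ by time $\varepsilon^2$, with one half of $f$ and one half of $g$ at each end. Start the exploration there, so that $S_0=1$. The rectangle $R_0$ has corners $p,q$ with $A(p)=w_0$ and $A(q)=-w_0$, and $|A|\le w_0$ on it.

Let $\pi$ be a positive right eigenvector, with eigenvalue $\rho_j$, of $P$ restricted to the allowed states. Then
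$$\pi(S_k)\,w_k^{\lambda'}\,\mathbf 1\{\text{all rounds so far are good and all states so far are allowed}\}$$
is a martingale. Stop it when it vanishes or when $w_k\ge\omega$, where $\omega$ is a small constant. This stopping time is bounded, and in the second case $w_k\le\omega/\eta$. Hence the second case has probability at least $c\varepsilon^{\lambda'}\ge c\varepsilon^\lambda$. If the state is then $2$, require one more good round, which returns it to $1$.

The final width lies in $[\omega,\omega/\eta^2]$. By (R3) and the geometric growth of the widths, each motion has run for time at most $\varepsilon^2+C(\eta)\omega^2$. Choose $\omega$ so that the width and these times are at most $\kappa/4$. By the reflections $s\mapsto-s$ and $t\mapsto-t$ we may assume, at the cost of a factor $4$, that the upper motions are now the right halves of $f$ and $g$.

Continue each motion for one more unit of time. Require its increment to stay within $\omega/4$ of the line of slope $1$ if it is upper, and of slope $-1$ if it is lower. This costs a constant factor and gives the first property of $G_j(\varepsilon)$. The continuation also satisfies (R1), within the time interval $[-1,1]$.

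It remains to construct the paths. Call a corner of $R_k$ a *peak* if $f=a_k$ and $g=b_k$ there. Suppose that $(s,t)\in\partial R_k$ has $f(s)=a_k$ and $g(t)=b_k$, say with $t$ an endpoint of its interval. Make the following detour:

1. Move $t$ outward until $g=b_k-\eta w_k$.
2. Move $s$ to any endpoint of its interval at which $f=a_k$.
3. Move $t$ back.

By (R1) for the next round, or for the final continuation, $A\ge\eta w_k>10\varepsilon$ along the detour. A symmetric detour applies when $s$ is an endpoint. Thus every such boundary point is joined to a peak, and all peaks of $R_k$ are joined to each other.

If $S_{k-1},S_k\ge1$, some peak of $R_{k-1}$ involves a motion that does not change sides in round $k$. This is clear if $S_{k-1}=2$. If $S_{k-1}=1$ and both motions of the peak changed sides, we would have $S_k=0$. The path in (R2) leads from this peak to a point of $\partial R_k$ with $f=a_k$ and $g=b_k$.

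By induction, $p$ is joined in $\{A>10\varepsilon\}$ to the final peak. On the segment from that peak to $(1,-1)$ we have $A\ge\omega/2$. If $j=2$, exchanging the roles of $f$ and $g$ gives the path from $q$. ∎

### Two lemmas

Let $V_1(\varepsilon,u)$ be the set of $z\in[0,1]^2$ with $|A(z)-u|<\varepsilon$ that are joined to the boundary of $[0,1]^2$ by a path in $\{A>u-\varepsilon\}$. Let $V_2(\varepsilon,u)$ consist of those points of $V_1(\varepsilon,u)$ that are also joined to the boundary by a path in $\{A<u+\varepsilon\}$.

**Lemma 6.1.** *For $0<\lambda<\lambda_j$ and every integer $m\ge1$,*
$$\alpha_m(\varepsilon):=\sup_u\big\|\operatorname{area}V_j(\varepsilon,u)\big\|_{L^m}\le C_m\,\varepsilon^{1+\lambda}.$$
*Consequently, for each $\zeta>0$, w.o.p. $\sup_u\operatorname{area}V_j(\varepsilon,u)\le\varepsilon^{1+\lambda_j-\zeta}$.*

**Proof.** Let $2d$ be the distance from $z$ to the boundary. If $z\in V_j(\varepsilon,u)$, the increments of $A$ around $z$ satisfy $E_j(2\varepsilon,d)$. Given the increments in $z+[-d,d]^2$, the variable $A(z)$ is normal with variance at least $d$. By Theorem 3.2(i),
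$$\mathbb P\big(z\in V_j(\varepsilon,u)\big)\le C(\varepsilon/\sqrt d)^{1+\lambda}.$$
This is integrable in $z$, which settles the case $m=1$.

It suffices now to treat $m\ge4$. Divide $[0,1]^2$ into $n^2$ equal squares. A path to the boundary of $[0,1]^2$ first reaches the boundary of the small square in which it starts. Hence
$$\operatorname{area}V_j(\varepsilon,u)\le n^{-2}\sum_Q\xi_Q .$$
Here $\xi_Q$ is the area of $V_j(\varepsilon\sqrt n,u_Q)$ for the rescaled increments in $Q$. The level $u_Q$ is determined by the value of $A$ at the lower left corner of $Q$.

Group the squares into $2n-1$ diagonals of slope $1$. Along one diagonal, let $\mathcal F_{i-1}$ be generated by $f$ and $g$ up to the lower left corner of the $i$th square. The level for that square and all earlier $\xi$'s are $\mathcal F_{i-1}$-measurable, while its increments are independent of $\mathcal F_{i-1}$. Rosenthal's inequality for nonnegative adapted sequences [Burkholder (1973), Hitczenko (1990)] states that
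$$\Big\|\sum_i\xi_i\Big\|_m\le K_m\Big(\Big\|\sum_i\mathbb E[\xi_i\mid\mathcal F_{i-1}]\Big\|_m+\Big(\sum_i\mathbb E\xi_i^m\Big)^{1/m}\Big).$$
Summing over the diagonals gives
$$\alpha_m(\varepsilon)\le2K_m\big(\alpha_1(\varepsilon\sqrt n)+n^{-1+1/m}\alpha_m(\varepsilon\sqrt n)\big).$$

Since $\lambda<1/2$ and $m\ge4$, we can fix $n$ with $2K_mn^{(1+\lambda)/2-1+1/m}\le1/2$. The function $\tilde\alpha(\varepsilon)=\varepsilon^{-1-\lambda}\alpha_m(\varepsilon)$ then satisfies
$$\tilde\alpha(\varepsilon)\le C+\tfrac12\tilde\alpha(\varepsilon\sqrt n).$$
It is at most $1$ for $\varepsilon\ge1$, so it is bounded.

For the last assertion, note that $V_j(\varepsilon,u)\subset V_j(2\varepsilon,u')$ when $|u-u'|\le\varepsilon$, and that $|A|\le1/\varepsilon$ on $[0,1]^2$ w.o.p. Apply Markov's inequality with large $m$, and sum over $u'\in\varepsilon\mathbb Z$ with $|u'|\le2/\varepsilon$. ∎

A *cell of type $j$* is a pair of independent Brownian motions $f,g$ on $[0,4]$ with $g(0)=0$. For $j=2$ we take $f(0)=0$. For $j=1$ we take $f(4)=4$ and let $f$ run backward. Write again $A(s,t)=f(s)-g(t)$.

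A point of $[0,4]^2$ is *marked* if there are points $p,q\in[0,4]^2$ within distance $\varepsilon^2$ of it such that:

* a path in $[0,4]^2\cap\{A>9\varepsilon\}$ joins $p$ to $(4,0)$;
* $A(q)<-9\varepsilon$ and, if $j=2$, a path in $[0,4]^2\cap\{A<-9\varepsilon\}$ joins $q$ to $(0,4)$.

The cell is *straight* if $|f(s)-s|\le1/10$ and $|g(t)-t|\le1/10$ on $[0,4]$.

**Lemma 6.2.** *Fix $\gamma\in(0,1/100)$. Call a cell successful if it is straight and its marked points have area at least $\varepsilon^{1+\lambda_j+2\gamma}$. For small $\varepsilon$, a cell is successful with probability at least $\varepsilon^{5\gamma}$.*

**Proof.** Take $G_j(\varepsilon)$ from Theorem 3.2(ii) with $\lambda=\lambda_j+\gamma$. Let $Z$ be the set of $z\in[2,2+\kappa]^2$ such that $|A(z)|\le\varepsilon$ and the increments around $z$ satisfy $G_j(\varepsilon)$. Let $\mathcal M$ be the area of $Z$ if the cell is straight, and $0$ otherwise.

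In a straight cell, $A\ge4/5$ where $s-t\ge1$, and $A\le-4/5$ where $t-s\ge1$. So the paths in $G_j(\varepsilon)$ extend to the corners, and every point of $Z$ is marked. Moreover, $Z$ lies in the analogue of $V_j((L+1)\varepsilon,0)$ for $[0,4]^2$. Lemma 6.1, after scaling and, if $j=1$, a reflection, gives
$$\mathbb E\mathcal M^2\le C\varepsilon^{2(1+\lambda_j-\gamma)} .$$

Fix $z=(s,t)\in[2,2+\kappa]^2$, and condition on increments in $z+[-1,1]^2$ that satisfy $G_j(\varepsilon)$. With probability at least $c$, the increments of $f$ on $[0,s-1]$ and $[s+1,4]$, and of $g$ on $[t+1,4]$, differ from the time increments by at most $\kappa$. Then $f$ is within $4\kappa$ of the identity.

The condition $|A(z)|\le\varepsilon$ now asks that $g(t-1)$ be within $\varepsilon$ of a given number, which is within $6\kappa$ of $t-1$. The transition density of Brownian motion with drift, killed on leaving an interval, is positive and continuous inside that interval. Hence, with probability at least $c\varepsilon$, this condition holds and $g$ stays within $7\kappa$ of the identity on $[0,t-1]$. The cell is then straight.

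It follows that $\mathbb E\mathcal M\ge c\varepsilon^{1+\lambda_j+\gamma}$. The Paley–Zygmund inequality gives $\mathbb P(\mathcal M\ge\frac12\mathbb E\mathcal M)\ge c\varepsilon^{4\gamma}$, which proves the lemma. ∎

### Proof of Proposition 4.2

Standard Brownian estimates show that w.o.p. each of $f,g$ has the following properties on $[-1,2]$:

* it is bounded by $\log(1/\varepsilon)$;
* it oscillates by at most $\varepsilon\log(1/\varepsilon)$ on intervals of length $\varepsilon^2$;
* it oscillates by at most $\varepsilon/2$ on intervals of length $\varepsilon^3$;
* it oscillates by at least $20\Delta$ on intervals of length $c_0$.

We work on this event and put $\gamma=\zeta/100$. Recall from (3.2) that $1+\lambda_j=4-2D_j$.

**(a)** Put $\varepsilon'=3\varepsilon\log(1/\varepsilon)$, and cover a neighborhood of $[0,1]^2$ by a fixed grid of squares of side $c_0/2$. Every point within $\varepsilon^2$ of $\Gamma_j$ belongs to the analogue of $V_j(\varepsilon',u)$ for its grid square. Here we use that a connected subset of an open set lies in one path component of that set.

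By Lemma 6.1, w.o.p. the $\varepsilon^2$-neighborhood of $\Gamma_j$ has area at most $\varepsilon^{4-2D_j-\gamma}$, for all $R,Y,u$. A maximal $\varepsilon^2$-separated subset of $\Gamma_j$ gives the covering.

**Setup for (b) and (c).** Put $h=\varepsilon^{21\gamma}$ and $n=\lfloor\Delta/(20h)\rfloor$. We use cells with parameter $\varepsilon/h$ in place of $\varepsilon$, scaled by $h$ in height and by $h^2$ in time. In the original units, marked points are again defined by the distance $\varepsilon^2$ and the heights $\pm9\varepsilon$. Such a cell is successful with probability at least $\varepsilon^{5\gamma}$, and its marked points then have area at least
$$h^4\varepsilon^{1+\lambda_j+2\gamma}=\varepsilon^{4-2D_j+86\gamma}. \tag{6.1}$$
Also, $(1-\varepsilon^{20\gamma})^n$ is smaller than any power of $\varepsilon$.

**(b)** Fix $z'\in\varepsilon^3\mathbb Z^2\cap[0,1]^2$, and consider the four motions formed by the increments of $f$ and $g$ from $z'$. For $1\le i\le n$, take the piece of each motion between its first visits to $10ih$ and to $10(i+1)h$. These pieces are independent.

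A piece of $f$ and a piece of $g$ with the same $i$ begin a cell of type 2. A straight cell ends before its pieces do, so success is a function $\chi$ of the two pieces, with values in $\{0,1\}$. Denote the four pieces with index $i$ by $f_\pm,g_\pm$. Two applications of the Cauchy–Schwarz inequality give
$$\mathbb E\big[\chi(f_+,g_+)\chi(f_+,g_-)\chi(f_-,g_+)\chi(f_-,g_-)\big]\ge(\mathbb E\chi)^4\ge\varepsilon^{20\gamma}.$$
Hence w.o.p., for every $z'$, there is an $i$ at which all four cells are successful.

Let $K$ be a continuum as in (b). One of its projections has length at least $c_0$, and $|f(s)-g(t)-u|\le\varepsilon$ on $K$. So there are points $z_0,z_1\in K$ whose first coordinates satisfy $f(s_1)\ge f(s_0)+3\Delta$. Let $z'$ be a grid point nearest to $z_0$, and let $K'$ be the union of $K$ and the segment $[z_0,z']$. Measure $f$, $g$ and $A$ from their values at $z'$. Then $|A|\le3\varepsilon$ on $K'$.

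Choose $i$ as above. Let $\mathcal R$ be the rectangle obtained by running each motion for time $4h^2$ beyond its first visit to $10ih$. The four cells occupy its corners. On $\mathcal R$ we have $f\le\Delta$, so $z_1\notin\mathcal R$. On the parts of $\partial\mathcal R$ between the cells, one of $f,g$ is at least $(10i+3.9)h$ and the other is at most $10ih$. Thus $|A|\ge3.9h>9\varepsilon$ there.

Pick one marked point in each cell. Its two paths, together with the segment $[p,q]$, cross the cell from one side of $\mathcal R$ to the adjacent side. These four crossings and the parts of $\partial\mathcal R$ between the cells form a closed curve in $\mathcal R$. The cells are convex and do not contain $z'$, so the curve winds once around $z'$. It does not wind around $z_1$.

Therefore $K'$ meets the curve, and it can do so only on one of the four segments $[p,q]$. The segment $[z_0,z']$ misses the cells, because $|f|\le\varepsilon$ on it. So $K$ passes within $\varepsilon^2$ of one of the four chosen points.

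The choice of the four points was arbitrary. Hence, in at least one cell, $K$ passes within $\varepsilon^2$ of *every* marked point. By (6.1), a maximal $\varepsilon^2$-separated subset of $K$ has at least $c\varepsilon^{-2D_2+86\gamma}$ points.

**(c)** Write $R=I\times J$ and $p=(s_0,t_0)$. Replace $g$ by $g+u$, so that $|Y-u-A|\le\varepsilon$. The field $A$ takes values above $3\Delta$ and below $-3\Delta$ on $R$, and both $f(I)$ and $g(J)$ have length at least $20\Delta$. So $[m_-,m_+]:=f(I)\cap g(J)$ has length at least $3\Delta$.

We first join $p$, within $R\cap\{A\ge\Delta\}$, to a point $(s,t)$ such that $[g(t),f(s)]\cap[m_-,m_+]$ has length at least $2\Delta$.

* If $g(t_0)>m_+-2\Delta$, then $f(s_0)>m_++\Delta$, and so $m_+=\max_Jg$. Move vertically to a minimum point of $g$.
* If $f(s_0)<m_-+2\Delta$, move horizontally to a maximum point of $f$, by the symmetric argument.
* Otherwise $p$ itself will do.

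Move $(s,t)$ to a nearest point of $R\cap\varepsilon^3\mathbb Z^2$. Shift $g$ by at most $\varepsilon$ so that $f(s)-g(t)\in\varepsilon\mathbb Z$. Now $|Y-u-A|\le2\varepsilon$. Choose $y\in g(t)+\varepsilon\mathbb Z$ with
$$[y,y+\Delta]\subset[g(t),f(s)]\cap f(I)\cap g(J).$$
Run $f$ from $s$ in a direction in which it reaches $y$ within $I$. Run $g$ from $t$ in a direction in which it reaches $y+\Delta$ within $J$.

For $1\le i\le n$, take the piece of $f$ between its first visits to $y+(10i+4)h$ and to $y+(10i-6)h$. Take also the piece of $g$ between its first visits to $y+10ih$ and to $y+10(i+1)h$. These two pieces begin a cell of type 1.

The cells are determined by the increments of $f$ and $g$ and by the following data: the grid point, the two directions, and the numbers $f(s)-y$ and $y-g(t)$, which lie in $\varepsilon\mathbb Z\cap[0,2\log(1/\varepsilon)]$. For fixed data, the $n$ pairs of pieces are independent. There are polynomially many possible data, so w.o.p. each of them yields a successful cell.

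This cell lies in $R$. Its corner $(4,0)$ is the pair of starting times of its pieces. On the rectangle between $(s,t)$ and that corner we have $A\ge4h$. Hence the positive paths of all its marked points lie in $U$. Now (c) follows from (6.1).

**(d)** Again replace $g$ by $g+u$. Then $\min_If-\max_Jg\ge-4\Delta-\varepsilon$, and so
$$\big(f(s_0)-\max_Jg\big)+\big(\min_If-g(t_0)\big)\ge\Delta-2\varepsilon .$$
Thus $Y>u$ on the whole vertical or the whole horizontal segment of $R$ through $p$.

Consider the cross formed by the vertical segment through a maximum point of $f$ and the horizontal segment through a minimum point of $g$. On it, $A\ge16\Delta-\varepsilon$. The cross meets the segment through $p$ and all four sides of $R$. ∎

### Proof of Theorem 4.1

Fix a compact set $T\subset O$ and small numbers $\zeta>0$ and $0<\theta<\delta/9$. Countably many such choices will suffice. After multiplying $X$ by a constant, we may assume $6c_0\le\sigma_1,\sigma_2\le1$ near $T$, for some $c_0>0$. Put
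$$r_0=\tfrac12,\qquad r_{k+1}=r_k^{1+\theta},\qquad\varepsilon_k^2=c_0r_k^\theta,\qquad\Delta_k=\frac{\sqrt{3r_k}}{\log(1/\varepsilon_k)} .$$

For each square $z+[0,3r_k]^2$ with $z\in r_k\mathbb Z^2$ that meets $T$, use the coupling of Proposition 2.1. All these couplings can be realized on one extension of the probability space. There are $O(r_k^{-2})$ such squares. By the Borel–Cantelli lemma, almost surely and for all large $k$, each of them satisfies (2.1), and its additive Brownian motion satisfies Proposition 4.2 with $\varepsilon=\varepsilon_k$. The rest of the proof is deterministic.

Let $\varphi$ be a trend that is Hölder continuous of order $1/2+\theta$ near $T$. Every trend has this property for small $\theta$. Put $\widetilde X=X-\varphi$. On a square as above, use the coordinates
$$z+3r_ky\mapsto(\sigma_1(z)y_1,\sigma_2(z)y_2).$$
For large $k$, the function $\widetilde X/\sqrt{3r_k}$ then has the form $Y-u$ with $|Y-A|\le\varepsilon_k$.

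So Proposition 4.2 applies to $\widetilde X$ on every square in $T$ of side $r_k$ or $2r_k$. A set of diameter $r_k/2$ has diameter at least $c_0$ in the new coordinates. The distance $\varepsilon_k^2$ in the new coordinates corresponds to an original distance between $3c_0r_{k+1}$ and $r_{k+1}/2$.

We also use the boundary bumping lemma. If $K$ is connected and closed in $O$, and $Q\subset O$ is a square centered at a point of $K$ with $K\not\subset Q$, then $K\cap Q$ contains a continuum joining the center to $\partial Q$.

**Upper bounds.** Fix $d>0$. For $j=2$, let $\Gamma$ be the union of the components of $\{\widetilde X=0\}$ of diameter at least $d$. For $j=1$, let $\Gamma$ be the boundary of a component $U$ of $\{\widetilde X>0\}$. In both cases intersect $\Gamma$ with a compact subset of the interior of $T$.

Let $Q$ be a square of side $r_k$ that meets $\Gamma$, with $k$ large, and let $2Q$ be its concentric double. Apply boundary bumping to the components of $\{\widetilde X=0\}$, or to the closure of $U$, and then apply Proposition 4.2(a) in $2Q$. This covers $\Gamma\cap Q$ by at most $(r_k/r_{k+1})^{D_j+\zeta}$ squares of side $r_{k+1}$.

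By induction, $\Gamma$ is covered by $Cr_k^{-D_j-\zeta}$ squares of side $r_k$. Hence its upper box dimension is at most $(1+\theta)(D_j+\zeta)$. Let $\theta,\zeta\to0$ and take countable unions. This proves all the upper bounds.

**Lower bounds.** For $j=2$, let $K\subset\{\widetilde X=0\}$ be a continuum in the interior of $T$. A *node of generation $k$* is a square of side $r_k$ centered at a point of $K$.

For $j=1$, let $U$ be a component of $\{\widetilde X>0\}$. A node of generation $k$ is a square of side $r_k$ that contains a point of $U$ where $\widetilde X\ge4\Delta_k$ and a point where $\widetilde X\le-4\Delta_k$.

Such nodes exist for large $k$. Indeed, choose $T$ so that its interior contains a path from $U$ to a point where $\widetilde X<0$. Follow this path by a chain of squares of side $r_k$ in which consecutive squares share a side. The first square contains a point of $U$ where $\widetilde X\ge5\Delta_k$, and the last contains a point where $\widetilde X\le-4\Delta_k$. By Proposition 4.2(d), the former property passes from each square to the next until the latter first holds. That square is a node.

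Now let $Q$ be a node of generation $k$, with $k$ large. Apply Proposition 4.2(c) if $j=1$, and boundary bumping with Proposition 4.2(b) if $j=2$. After thinning by a constant factor, we obtain at least $(r_k/r_{k+1})^{D_j-\zeta}$ points of $Q$ that are $3r_{k+1}$-separated. Each is the center of a node of generation $k+1$. For $j=1$ this uses
$$\varepsilon_k\sqrt{3r_k}=\sqrt{3c_0r_{k+1}}\ge4\Delta_{k+1}.$$
The doubles of the new nodes are disjoint and lie in $2Q$.

Start from one node whose double lies in $T$, and iterate. The doubled nodes shrink to a compact set, which is contained in $K$ if $j=2$ and in $\partial U$ if $j=1$. Divide a unit mass equally among the children at each step.

A doubled node of generation $k$ has mass at most $Cr_k^{D_j-\zeta}$. A ball of radius $r\in[r_{k+1},r_k)$ meets a bounded number of them, so its mass is at most $Cr^{(D_j-\zeta)/(1+\theta)}$. By the mass distribution principle, the Hausdorff dimension of $K$, or of $\partial U$, is at least $(D_j-\zeta)/(1+\theta)$. Letting $\theta,\zeta\to0$ completes the proof. ∎
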